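\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\wM}{\widetilde M}

\begin{document}
\parskip.3em

\title{Circular handle decompositions and fibering of regular covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how small a Heegaard splitting, or a circular handle
decomposition, of a non-fibered regular cover of a closed hyperbolic
3--manifold $M$ can be. There is a constant $c=c(M)>0$ such that every
regular cover of degree $d$ and Heegaard genus at most $c\sqrt d$ fibers
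over the circle. Lackenby had proved this for genus $o(d^{1/4})$. The
exponent $1/2$ is optimal: we construct a manifold $M$ with a tower of
regular covers, none of them fibered, of Heegaard genus at most
$3\sqrt d+3$. In particular, a tower of regular covers with zero Heegaard
gradient need not contain a fibered manifold. Every exponent between $1/2$
and $1$ is attained by a tower of non-fibered regular covers.
\end{abstract}

\maketitle

\section{Introduction}

A primitive class $\alpha\in H^1(M;\Z)$ of a 3--manifold $M$ can be
represented by a Morse function $M\to S^1$ whose critical points have index
1 and 2. Such a function presents $M$, cut along a level surface $F$, as
$F\times I$ with $h$ 1--handles and $h$ 2--handles attached. This is a
\emph{circular handle decomposition}, and the least possible $h$ is the
\emph{handle number} of $\alpha$. It vanishes exactly when $\alpha$ is the
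class of a fibration, so it measures how far $\alpha$ is from fibering
(see \cite{Goda,PRW,MG}). Manjarrez-Guti\'errez, N\'u\~nez and
Ram\'\i rez-Losada \cite{MNR} studied the knots that come closest to
fibering in this sense. They showed, for example, that a non-fibered
rational knot has handle number one, whatever its genus.

How close a manifold can come to fibering without doing so is also a basic
question about finite covers. Let $M$ be closed and hyperbolic, and let
$\wM\to M$ be a cover of degree $d$. The Heegaard genus $g(\wM)$ is at most
linear in $d$, and the obvious way to make it much smaller is to unwind a
fibration. Lackenby \cite{La06} defined the \emph{Heegaard gradient} of a
family of covers as the infimum of $(2g(\wM)-2)/d$. He conjectured that the
gradient of the family of all finite covers vanishes only if $M$ is virtually
fibered. This is now a consequence of Agol's virtual fibering theorem
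\cite{Agol}, which, however, does not say which covers fiber.

For a prescribed family of covers the following is known. The cyclic covers
dual to a class have zero gradient only if the class is fibered
(\cite{La06}, Theorem~1.11; see also \cite{DFV,DeB}). For a sequence of
regular covers, Lackenby \cite{La04} proved that $g(\wM)=o(d^{1/2})$
eventually forces $b_1(\wM)>0$, and that $g(\wM)=o(d^{1/4})$ eventually
forces $\wM$ to fiber. Renard \cite{Re2} gave fibering criteria of this kind
in terms of circular decompositions. For irregular covers there are much
weaker criteria, due to Maher \cite{Maher} and Renard \cite{Re1}.

This leaves a natural problem: find the least possible growth of the
Heegaard genus of non-fibered regular covers. The cyclic case suggests that
it might be linear. We show that it is $\sqrt d$. Namely, \emph{every
non-fibered regular cover of $M$ has Heegaard genus greater than
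$c(M)\sqrt d$} (Theorem~\ref{main}), and \emph{there is a manifold $M$ with a
tower of non-fibered regular covers of genus at most $3\sqrt d+3$}
(Theorem~\ref{tower}).

The first half of the paper is constructive. In Section~\ref{secblocks} we
consider the cobordism obtained by gluing a solid torus to $F\times I$ along
an annulus. Cobordisms of this type also drive the arguments of Sections~5
and~6 of \cite{MNR}. They have a one-handled decomposition, and we observe
that they keep it in cyclic covers of arbitrarily large degree.

In Section~\ref{sectower} we use this to build a tower of non-fibered
hyperbolic manifolds, all of handle number one, whose cyclic covers include
regular metacyclic covers of the bottom manifold. A computation modulo 3
shows that these covers have first Betti number one, so that no new
fibration appears. They have zero Heegaard gradient, and they realize every
growth exponent in $[1/2,1]$.

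In Section~\ref{secshort} we turn to the lower bound. We apply the theorem of
Breuillard and Tointon \cite{BT} on finite groups of large diameter, which
they used to sharpen Lackenby's criterion for positive Betti number. It
provides a very short cohomology class on a cover of bounded degree.

In Section~\ref{secmain} we show that this class must be fibered. The point
is that the estimate of DeBlois \cite{DeB} for non-fibered surfaces is linear
in the Thurston norm, and so it can be applied to classes that vary with the
cover. The same threshold $\sqrt d$ follows for circular decompositions
(Corollary~\ref{circular}).

Our results concern regular covers of closed manifolds. We do not know the
correct threshold for irregular covers, nor whether a tower as above can be
chosen with trivial intersection of fundamental groups.

\section{Preliminaries}

Manifolds are orientable and, unless they are preimages or dual surfaces,
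connected. Covers have finite degree unless we say otherwise. We write $g(M)$
for the Heegaard genus, $g(F)$ for the genus of a surface, $\rk$ for the
least number of generators of a group, and $x$ for the Thurston norm
\cite{Thnorm}. If $M$ is closed and hyperbolic, then $x$ is a norm on
$H^1(M;\mathbb R)$, it is at least 2 on non-zero integral classes, and
$2\leq\rk(\pi_1M)\leq g(M)$.

\subsection{Circular decompositions}

Let $M$ be closed, and let $F\subset M$ be a closed connected surface dual to
a primitive class $\alpha$. A \emph{circular handle decomposition based on
$F$} is a description of $M$, cut along $F$, as
$$(F\times I)\cup B\cup P,$$
where $B$ consists of $h$ 1--handles and $P$ of $h$ 2--handles, all attached
on the side of $F\times\{1\}$. The surface between $B$ and $P$ has genus
$g(F)+h$. The \emph{circular genus} $cg(M,\alpha)$ is the least value of
$g(F)+h$ over all such decompositions.

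\begin{remark}\label{stack}
\textbf{Cyclic covers}. The $n$--fold cyclic cover dual to $\alpha$ is a
union of $n$ copies of $(F\times I)\cup B\cup P$. After reordering the
handles, it has a circular decomposition with $nh$ 1--handles based on a copy
of $F$.
\end{remark}

\begin{lemma}\label{genus}
If $M$ has a circular decomposition with $h$ 1--handles based on $F$, then
$g(M)\leq 2g(F)+h+1$.
\end{lemma}
\begin{proof}
The product $F\times I$ is made of one 0--handle, $2g(F)$ 1--handles and one
2--handle. Attach $B$ and $P$. Then close up with a second copy of
$F\times I$, glued along both ends; it contributes one 1--handle, $2g(F)$
2--handles and one 3--handle. Altogether there are one 0--handle and
$2g(F)+h+1$ 1--handles.
\end{proof}

\subsection{The diameter of a cover}\label{secdiam}

Let $M$ be closed and hyperbolic, and write $\Gamma=\pi_1M$. Fix a finite
symmetric generating set $S\subset\Gamma$ containing 1. If $\wM\to M$ is a
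regular cover with deck group $G$, its \emph{diameter} $\gamma$ is the
diameter of $G$ in the word metric given by $S$. The letter $C$ denotes
positive constants that depend only on $M$ and on such fixed choices; its
value may change from line to line.

The \emph{Cheeger constant} of $\wM$ is the infimum of
$\area(\partial A)/\vol(A)$ over smooth domains $A$ with
$0<\vol(A)\leq\vol(\wM)/2$.

\begin{theorem}[Lackenby \cite{La06}, Theorem~4.1]\label{cheeger}
The Cheeger constant of a closed hyperbolic 3--manifold $\wM$ is at most
$8\pi(g(\wM)-1)/\vol(\wM)$.
\end{theorem}

We combine this with a standard averaging argument.

\begin{lemma}\label{diam}
There is a constant $C_1$ such that every regular cover $\wM\to M$ of degree
$d>1$ and diameter $\gamma$ satisfies $d\leq C_1\,\gamma\,g(\wM)$.
\end{lemma}
\begin{proof}
Let $D\subset\mathbb H^3$ be a Dirichlet domain for $\Gamma$, and let $U$ be
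a ball containing $sD$ for all $s\in S$. Let $A\subset\wM$ be a smooth domain
with $m=\vol(A)/\vol(\wM)\leq1/2$, and let $f$ be the lift to $\mathbb H^3$
of its characteristic function. For $q\in\Gamma$, let $\bar f(q)$ be the mean
of $f$ on $qD$, and let $p(q)$ be the area of the preimage of $\partial A$ in
$qU$. Both numbers depend only on the image of $q$ in the deck group $G$. The
$L^1$ Poincar\'e inequality on the ball $qU$ gives
$$\int_{qD}|f-\bar f(q)|\leq Cp(q),\qquad
|\bar f(qs)-\bar f(q)|\leq Cp(q)\quad(s\in S).$$
Also $\sum_{q\in G}p(q)\leq C\area(\partial A)$, since $U$ is covered by
finitely many translates of $D$.

Every $w\in G$ is a product of at most $\gamma$ elements of $S$. Hence
$\sum_{q\in G}|\bar f(qw)-\bar f(q)|\leq C\gamma\area(\partial A)$. Averaging
over $w$, we get $\sum_{q\in G}|\bar f(q)-m|\leq C\gamma\area(\partial A)$.
Therefore
$$\vol(A)\leq 2(1-m)\vol(A)=\int_{\wM}|1_A-m|\leq C\gamma\area(\partial A).$$
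So the Cheeger constant of $\wM$ is at least $1/(C\gamma)$. Now apply
Theorem~\ref{cheeger}, with $\vol(\wM)=d\vol(M)$.
\end{proof}

\subsection{Non-fibered classes and rank}

An action on a tree is \emph{$k$--acylindrical} if no non-trivial element
fixes a segment of length greater than $k$. It is \emph{minimal} if there is
no proper invariant subtree.

\begin{theorem}[DeBlois \cite{DeB}]\label{deblois}
Let $F$ be a connected two-sided incompressible surface in a closed
hyperbolic 3--manifold $M$. If $F$ is neither a fiber nor a semi-fiber, then
the action of $\pi_1M$ on the tree dual to $F$ is
$(14g(F)-12)$--acylindrical.
\end{theorem}

\begin{theorem}[Weidmann \cite{We}]\label{weidmann}
If a finitely generated, non-cyclic, freely indecomposable group $N$ acts
minimally and $k$--acylindrically on a tree $T$, then $N\backslash T$ has at
most $1+2k(\rk(N)-1)$ vertices.
\end{theorem}

The next lemma is the argument of \cite{DFV} and \cite{DeB} for cyclic
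covers. It applies equally to arbitrary covers.

\begin{lemma}\label{rank}
Let $M$ be closed and hyperbolic, and let $\varphi\in H^1(M;\Z)$ be a
primitive class that is not fibered. If $N\leq\pi_1M$ has finite index and
$\varphi(N)=n\Z$, $n>0$, then
$$\rk(N)\geq\frac{n}{16\,x(\varphi)}.$$
\end{lemma}
\begin{proof}
Let $F$ be a norm-minimizing surface dual to $\varphi$ such that no non-empty
union of components is null-homologous. Its components are incompressible and
of genus at least two. Let $\mathcal G$ be the graph dual to $F$. The
homomorphism $\varphi$ factors through the epimorphism
$\pi_1M\to\pi_1\mathcal G$, so the image of $N$ in $\pi_1\mathcal G$ has index
at least $n$. If $\pi_1\mathcal G$ has rank at least two, this image is free
of rank at least $n+1$, and we are done.

Otherwise $\pi_1\mathcal G\cong\Z$. By the choice of $F$, the graph
$\mathcal G$ has no separating edge, so it is a cycle; for the same reason its
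edges are coherently oriented. Since $\varphi$ is primitive, there is only
one edge. Thus $F$ is connected and non-separating, and it is neither a fiber
nor a semi-fiber. By Theorem~\ref{deblois}, the action on the dual tree $T$
is $k$--acylindrical with $k=7x(\varphi)+2\leq 8x(\varphi)$.

The action of $N$ is minimal, because $N$ has finite index, and $N$ is
non-cyclic and freely indecomposable, because it is the group of a closed
hyperbolic manifold. There is a $\varphi$--equivariant map from the vertices
of $T$ onto $\Z$, so $N\backslash T$ has at least $n$ vertices.
Theorem~\ref{weidmann} gives $n\leq 2k\rk(N)$.
\end{proof}

\section{Blocks and one-handled covers}\label{secblocks}

Let $F$ be a closed surface, let $c\subset F$ be an essential simple closed
curve, and let $A\subset F\times\{1\}$ be an annular neighbourhood of
$c\times\{1\}$. Glue a solid torus $V$ to $F\times I$ by identifying $A$ with
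an annulus of $\partial V$ that winds $a\geq1$ times around $V$. We call
$$Q=(F\times I)\cup_AV$$
a \emph{block} over $(F,c)$ of \emph{index} $a$. Both components of
$\partial Q$ are homeomorphic to $F$.

\begin{lemma}\label{block}
Let $Q$ be a block over $(F,c)$ of index $a$.
\begin{enumerate}
\item $Q$ is obtained from $F\times I$ by attaching one 1--handle and one
2--handle on the side of $F\times\{1\}$. Also
$H_*(Q,F\times\{0\};\Z[1/a])=0$.
\item If $\psi:\pi_1Q\to\Z/m$ takes $c$ to a generator, then the cover of $Q$
defined by $\psi$ is a block over a connected $m$--fold cover of $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Insert a collar $A\times I$ between $F\times I$ and $V$, and divide $A$
into two rectangles by spanning arcs. The first rectangle, times $I$, is a
1--handle joining $F\times I$ to $V$; the second gives a 2--handle. The solid
torus consists of a 0--handle and a 1--handle, and its 0--handle cancels the
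joining 1--handle. The 2--handle runs $\pm a$ times, algebraically, over the
remaining 1--handle.

(2) Each of $F\times I$, $A$ and $V$ contains a copy of $c$, so each has
connected preimage. The preimage of $V$ is a solid torus, and the preimage of
$A$ is an annulus that is homotopically non-trivial in it.
\end{proof}

\begin{corollary}\label{onehandled}
Let $M$ be obtained from a block $Q$ over $(F,c)$ by identifying its two
boundary components. Let $Y\to M$ be a cover of degree $m$ whose restriction
over $Q$ is as in Lemma~\ref{block}~(2), and let $\widetilde F\subset Y$ be
the preimage of $F$. Then $Y$ has a circular decomposition with one 1--handle
based on $\widetilde F$. The $n$--fold cyclic cover $Y'$ of $Y$ dual to
$\widetilde F$ has one with $n$ 1--handles, and
$$g(Y')\leq 2g(\widetilde F)+n+1.$$
\end{corollary}
\begin{proof}
Apply Lemma~\ref{block}, Remark~\ref{stack} and Lemma~\ref{genus}.
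\end{proof}

The cover $Y'\to M$ has degree $mn$, while its genus is $O(m+n)$. We will
arrange that $m=n$, that $Y'\to M$ is regular, and that $Y'$ does not fiber.

Blocks arise from Dehn surgery. Let $\mu$ be a meridian of
$c\times\{1/2\}\subset F\times I$, and let $\lambda$ be the longitude given
by the surface $F\times\{1/2\}$. Write $\langle\ ,\ \rangle$ for the
intersection form of $F$, and, for $r\in\mathbb Q$, put
$$T_r(y)=y+r\langle c,y\rangle c,\qquad y\in H_1(F;\mathbb Q).$$

\begin{lemma}\label{surgery}
Let $Q$ be the result of surgery on $c\times\{1/2\}$ along the slope
$a\mu+b\lambda$, with $a\geq1$. Then $Q$ is a block of index $a$. The
inclusions $i_0,i_1:F\to Q$ of its two ends are $\Z[1/a]$--homology
equivalences, and on $H_1$ we have $i_1=i_0\circ T_{\varepsilon b/a}$. The
sign $\varepsilon$ does not depend on $a$ or $b$.
\end{lemma}
\begin{proof}
Let $A_c\subset F$ be an annular neighbourhood of $c$. Surgery turns
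$A_c\times[1/4,1]$ into a solid torus $V$, in which $\lambda$ winds $a$
times. The rest of $Q$ is a copy of $F\times I$ meeting $V$ in an annulus with
core $\lambda$. So $Q$ is a block. The same description holds from the other
end, and Lemma~\ref{block}~(1) gives the homology equivalences. If $y$ is a
curve in $F$, the annulus $y\times I$ shows that
$i_1(y)-i_0(y)=\pm\langle c,y\rangle\mu$ in the exterior of
$c\times\{1/2\}$, with a sign independent of $y$. In $H_1(Q)$ we have
$a\mu=-b\lambda=-b\,i_0(c)$.
\end{proof}

\section{A tower of non-fibered covers}\label{sectower}

The purpose of this section is to prove the following.

\begin{theorem}\label{tower}
There is a closed hyperbolic 3--manifold $M$ with regular covers
$M_{k,j}\to M$, for $0\leq k\leq j$, such that:
\begin{enumerate}
\item the deck group is $\Z/3^k\rtimes\Z/3^j$, and $M_{k',j'}$ covers
$M_{k,j}$ if $k'\geq k$ and $j'\geq j$;
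\item $b_1(M_{k,j})=1$, and $M_{k,j}$ does not fiber over the circle;
\item $M_{k,j}$ has a circular decomposition with $3^j$ 1--handles based on a
surface of genus $3^k+1$;
\item $3^j/32\leq\rk(\pi_1M_{k,j})\leq g(M_{k,j})\leq 3^{j+1}+3$.
\end{enumerate}
In particular, the covers $M_{k,k}$ form a tower of non-fibered regular covers
of degree $d=9^k$ and Heegaard genus at most $3\sqrt d+3$.
\end{theorem}

\subsection{The base manifold}

We include a proof of the following well-known fact (compare \cite{LM}).

\begin{lemma}\label{hyp}
Let $N_f$ be the mapping torus of a pseudo-Anosov homeomorphism $f$ of a
closed surface $F$, and let $c$ be an essential simple closed curve in a
fiber. Then the exterior $E$ of $c$ in $N_f$ is hyperbolic.
\end{lemma}
\begin{proof}
The manifold $N_f$ is hyperbolic and $c$ is not null-homotopic in it. So $E$
is irreducible and is not Seifert fibered. By Thurston's hyperbolization
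theorem, it suffices to show that an incompressible torus $T\subset E$ is
$\partial$--parallel.

Let $F_c$ be the intersection with $E$ of the fiber that contains $c$.
Cutting $E$ along $F_c$ gives $F\times I$. Isotope $T$ to meet $F_c$
minimally. Since $T$ cannot lie in $F\times I$, it is cut into incompressible
annuli, and each one is vertical or parallel into $F\times\partial I$. By
minimality, an annulus of the second kind is parallel to an annulus that is
not contained in $F_c$, and so both of its boundary curves are isotopic to
$c$ in the fiber.

Suppose there is a vertical annulus. A maximal string of consecutive vertical
annuli either is all of $T$, or has annuli of the second kind at both ends.
In either case a non-zero power of $f$ fixes the isotopy class of an
essential curve, which is impossible. So all the annuli are of the second
kind. Then $T$ can be isotoped into a regular neighbourhood of $c$, and it is
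$\partial$--parallel in $E$.
\end{proof}

Now let $F$ have genus two. Let $e_1,\dots,e_4$ be a symplectic basis of
$H_1(F)$, with $\langle e_1,e_2\rangle=\langle e_3,e_4\rangle=1$, where $e_1$
is the class of a simple closed curve $c$. Every symplectic automorphism of
$H_1(F)$ is induced by a pseudo-Anosov homeomorphism \cite{Pa}. Choose a
pseudo-Anosov $f$ with
$$f_*e_1=e_1+3e_2,\qquad f_*e_2=e_2,\qquad f_*e_3=-e_3,\qquad f_*e_4=-e_4.$$
Let $M$ be obtained from $N_f=(F\times I)/\bigl((y,1)\sim(f(y),0)\bigr)$ by
surgery on $c\times\{1/2\}$ along $a\mu+b\lambda$, where
$$b=-3\varepsilon,\qquad a\equiv1\pmod 3,\qquad a>9.$$
By Lemma~\ref{hyp} and Thurston's Dehn surgery theorem \cite{Thnotes}, we can
choose $a$ so that $M$ is hyperbolic. Cutting $M$ along $F=F\times\{0\}$ gives
a block $Q$.

Write $\Gamma=\pi_1M$. Let $\varphi:\Gamma\to\Z$ be dual to $F$, let
$K=\ker\varphi$, and let $X$ be the infinite cyclic cover, with
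$\pi_1X=K$. It is a union of copies of $Q$. By Lemma~\ref{surgery}, the
inclusion of a lift of $F$ in $X$ is a $\Z[1/a]$--homology equivalence, and
one generator of the deck group acts on $H_1(X;\Z[1/a])=\Z[1/a]^4$ as
$f_*\circ T_{\varepsilon b/a}^{-1}=f_*\circ T_{3/a}$. This map has matrix
\begin{equation}\label{matrix}
B=\begin{pmatrix}1&3/a\\ 3&1+9/a\end{pmatrix}\oplus
\begin{pmatrix}-1&0\\0&-1\end{pmatrix}.
\end{equation}
Choose $\tau\in\Gamma$, with $\varphi(\tau)=\pm1$, such that conjugation by
$\tau$ induces $B$. Then $\Gamma=K\rtimes\langle\tau\rangle$.

\begin{remark}\label{notfg}
\textbf{The group $K$ is not finitely generated}. If it were, $B$ would
preserve a lattice in $H_1(X;\mathbb Q)$, and its trace would be an integer.
But its trace is $9/a$. In particular $\varphi$ is not fibered.
\end{remark}

\subsection{The covers}

The polynomial $as^2-3s-1$ is congruent to $s^2-1$ modulo 3. By Hensel's
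lemma it has a root $s$ in the ring $\Z_3$ of 3--adic integers. Put
$\zeta=1+3s$, and define $\psi:K\to\Z_3$ through $H_1(X;\Z[1/a])$ by
$$\psi(e_1)=1,\qquad\psi(e_2)=s,\qquad\psi(e_3)=\psi(e_4)=0.$$
We have $\psi(Be_1)=1+3s=\zeta$, and
$\psi(Be_2)=s+3(1+3s)/a=s+3s^2=\zeta s$. Hence
$\psi(\tau\kappa\tau^{-1})=\zeta\psi(\kappa)$ for all $\kappa\in K$.

Since $\zeta\equiv1\pmod3$, we have $\zeta^{3^j}\equiv1\pmod{3^k}$ for
$j\geq k$. So the formula $\kappa\tau^i\mapsto(\psi(\kappa),i)$ defines an
epimorphism
$$\Gamma\longrightarrow\Z/3^k\rtimes\Z/3^j,$$
where the generator of $\Z/3^j$ acts by multiplication by $\zeta$. Let
$M_{k,j}$ be the cover corresponding to its kernel.

Let $Y_k$ be the cover of $M$, of degree $3^k$, corresponding to the subgroup
$$\{\kappa\tau^i:\psi(\kappa)\equiv0\bmod 3^k,\ i\in\Z\}.$$
Its restriction over $Q$ is the cyclic cover defined by $\psi$ modulo $3^k$,
and $\psi(c)=1$. So Corollary~\ref{onehandled} applies to $Y_k$. The preimage
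of $F$ in $Y_k$ has genus $3^k+1$, and $M_{k,j}$ is the $3^j$--fold cyclic
cover of $Y_k$ dual to it.

\subsection{Betti numbers}

The use of information modulo $p$ to control Betti numbers in a tower is in
the spirit of Boston and Ellenberg \cite{BE}. The estimate below is a simple
case of the known bounds for twisted Betti numbers in terms of cup products
(see \cite{PS}).

\begin{lemma}\label{betti}
$b_1(M_{k,j})=1$.
\end{lemma}
\begin{proof}
Put $n=3^j$, and let $W=M_{0,j}$ be the $n$--fold cyclic cover of $M$. The
first summand of $B$ in \eqref{matrix} has determinant 1 and trace greater
than 2, and $n$ is odd. So $B^n-I$ is invertible over $\mathbb Q$, and the
Wang sequence gives $b_1(W)=1$.

Modulo 3 we have $B^n\equiv I\oplus(-I)$. By the Wang sequence again,
$H^1(W;\F_3)$ has a basis $z_0,z_1,z_2$, where $z_0$ is dual to a lift of
$F$, and $z_1,z_2$ restrict on this lift to the classes $e_1^*,e_2^*$ of the
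dual basis. Thus
$$(z_0\cup z_1\cup z_2)[W]=\pm(e_1^*\cup e_2^*)[F]\neq0.$$
The triple cup product is then a non-zero alternating form on a
three-dimensional space. It follows that
\begin{equation}\label{cup}
y,z\in H^1(W;\F_3),\quad y\neq0,\quad y\cup z=0\quad\Longrightarrow\quad
z\in\F_3\,y.
\end{equation}

The cover $M_{k,j}\to W$ is cyclic, defined by the epimorphism
$\theta:\pi_1W\to\Z/3^k$ with $\theta(\kappa\tau^{ni})=\psi(\kappa)$. Hence
$$H^1(M_{k,j};\mathbb C)=\bigoplus_\chi H^1(W;\mathbb C_\chi),$$
where $\chi$ runs over the characters $\chi=\omega^\theta$ with
$\omega^{3^k}=1$. We must show that the summands with $\omega\neq1$ vanish.

Fix $\omega\neq1$, and let $R$ be the localization of $\Z[\omega]$ at the
prime $\varpi=\omega-1$. This is a discrete valuation ring with residue field
$\F_3$. Also $3\in\varpi^2R$, so $R/\varpi^2=\F_3[\varpi]/(\varpi^2)$. Put
$H=H^1(W;R_\chi)$, a finitely generated $R$--module. Since
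$H^0(W;R_\chi)=0$, the coefficient sequence
$0\to R_\chi\xrightarrow{\varpi}R_\chi\to\F_3\to0$ gives an exact sequence
$$0\to\F_3\to H\xrightarrow{\ \varpi\ }H\to H^1(W;\F_3).$$
So $H$ has non-zero torsion, and $H/\varpi H$ embeds in $H^1(W;\F_3)$.

Let $v:\pi_1W\to R_\chi$ be a cocycle, and write $v\equiv v_0+\varpi v_1$
modulo $\varpi^2$, where $v_0$ and $v_1$ take values in $\F_3$. Let
$\bar\theta\neq0$ be the reduction of $\theta$ modulo 3. Then
$\chi\equiv1+\varpi\bar\theta$ modulo $\varpi^2$, and the cocycle identity
$v(pq)=v(p)+\chi(p)v(q)$ gives
$$v_1(pq)-v_1(p)-v_1(q)=\bar\theta(p)v_0(q).$$
Thus $\bar\theta\cup v_0=0$, and $v_0\in\F_3\bar\theta$ by \eqref{cup}. So
$H/\varpi H$ has dimension at most one, and $H$ is cyclic. A cyclic
$R$--module with non-zero torsion is a torsion module. Therefore
$H^1(W;\mathbb C_\chi)=H\otimes_R\mathbb C=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tower}]
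Part (1) holds by construction. Suppose that $M_{k,j}$ fibers. By
Lemma~\ref{betti}, the group of the fiber is $K\cap\pi_1M_{k,j}$, which has
finite index in $K$. Then $K$ is finitely generated, contrary to
Remark~\ref{notfg}. This proves (2).

Corollary~\ref{onehandled} gives (3), and also
$$g(M_{k,j})\leq2(3^k+1)+3^j+1\leq3^{j+1}+3.$$
Finally, $x(\varphi)=2$ and $\varphi(\pi_1M_{k,j})=3^j\Z$. So the lower bound
in (4) follows from Lemma~\ref{rank}.
\end{proof}

\begin{remark}
\textbf{A tower with handle number one}. The manifold $Y_k$ is covered by
$M_{k,k}$, so it does not fiber. By Corollary~\ref{onehandled}, the manifolds
$Y_k$ form an infinite tower of closed hyperbolic manifolds of handle number
exactly one. They are closed analogues of the one-handled knots of
\cite{MNR}.
\end{remark}

\section{Large diameter and short cohomology classes}\label{secshort}

We return to an arbitrary closed hyperbolic manifold $M$, with $\Gamma$ and
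$S$ as in Section~\ref{secdiam}. We show that a regular cover of large
diameter unwinds a short cohomology class of a cover of bounded degree. We
need a special case of a theorem of Breuillard and Tointon, which rests on
the structure theory of approximate groups \cite{BGT}.

\begin{theorem}[Breuillard and Tointon \cite{BT}, Theorem~4.1]\label{bt}
There is an absolute constant $C_0$ with the following property. Let $G$ be a
finite group with a symmetric generating set $S$ containing 1, and suppose
that its diameter satisfies $\gamma\geq\max\{C_0,|G|^{1/3}\}$. Then there are
subgroups $H\leq G_1\leq G$ such that $H$ is normal in $G$, every element of
$H$ has length at most $\sqrt\gamma$, the index $[G:G_1]$ is at most $C_0$,
and $G_1/H$ is nilpotent of class at most $C_0$.
\end{theorem}

Breuillard and Tointon also show that a subgroup of bounded index has a cyclic
quotient of diameter comparable to $\gamma$. The next lemma is the
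cohomological form of that statement, and we derive it from
Theorem~\ref{bt}.

\begin{lemma}\label{short}
There are constants $\gamma_0$ and $C_2$ with the following property. Let
$\wM\to M$ be a regular cover of degree $d$ and diameter
$\gamma\geq\max\{\gamma_0,d^{1/3}\}$. Then there are an intermediate cover
$\wM\to M_1\to M$, with $M_1\to M$ of degree at most $C_0$, and a non-zero
class $u\in H^1(M_1;\mathbb Q)$ such that:
\begin{enumerate}
\item $u(\pi_1\wM)\subset\Z$;
\item $x(u)\leq C_2/\gamma$;
\item $u$ is represented by a closed 1--form of pointwise norm at most
$C_2/\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $N=\pi_1\wM$, and apply Theorem~\ref{bt} to $G=\Gamma/N$. Let
$\Gamma_1=\pi_1M_1$ be the preimage of $G_1$. The group $\Gamma$ has only
finitely many subgroups of index at most $C_0$. For each of them fix, in
advance, a finite symmetric generating set $S_1$ and a Euclidean norm on
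$V=H_1(M_1;\mathbb R)$. All constants below can then be chosen to depend only
on $M$.

Put $P=G_1/H$, let $P=P_1\geq P_2\geq\cdots$ be its lower central series, and
let $\delta$ be the diameter of $P/P_2$ with respect to $S_1$. We first show
that
\begin{equation}\label{abel}
\delta\geq\gamma/C.
\end{equation}
For $i\geq2$, the iterated commutator induces a multilinear map
$(P/P_2)^i\to P_i/P_{i+1}$, whose values on elements of $S_1$ generate
$P_i/P_{i+1}$. By linearity in the first variable, every element of
$P_i/P_{i+1}$ is a product of commutators $[w,s_2,\dots,s_i]$, one for each
$(s_2,\dots,s_i)\in S_1^{i-1}$. Each $w$ matters only modulo $P_2$, so it can
be taken of length at most $\delta$. As $P$ has class at most $C_0$, the
diameter of $P$ is at most $C(\delta+1)$. Every coset of $G_1$ in $G$ has a
representative of length at most $C_0$. Hence
$$\gamma\leq C_0+C(\delta+1)+\sqrt\gamma,$$
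and \eqref{abel} follows if $\gamma_0$ is large.

Let $\Lambda\subset V$ be the image of the kernel of
$H_1(M_1;\Z)\to P/P_2$. It has finite index in the lattice of integral
classes, and it contains the image of $N$. Let $\rho$ be the covering radius
of $\Lambda$, that is, the greatest distance from a point of $V$ to
$\Lambda$. Every element of $P/P_2$ is the image of a class of $H_1(M_1;\Z)$
whose image in $V$ has norm at most $\rho$. Such a class has word length at
most $C(\rho+1)$, so $\delta\leq C(\rho+1)$. If $\gamma_0$ is large, we
conclude from \eqref{abel} that $V\neq0$ and $\rho\geq\gamma/C$.

By the transference theorem of the geometry of numbers \cite{Ba}, the lattice
dual to $\Lambda$ contains a non-zero vector $u$ with
$\|u\|\leq\dim V/(2\rho)$. Then $u$ is a rational class, it satisfies (1),
and $\|u\|\leq C/\gamma$. Parts (2) and (3) follow, because all norms on
$H^1(M_1;\mathbb R)$ are equivalent.
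\end{proof}

\section{Regular covers of small genus are fibered}\label{secmain}

We now prove the lower bound. The plan is to bound the genus $g$ of a cover in
two ways by means of its diameter $\gamma$. On one hand $g\geq d/(C\gamma)$,
by Lemma~\ref{diam}. On the other hand, if the short class of
Lemma~\ref{short} is not fibered, then $g\geq\gamma/C$, by Lemma~\ref{rank}.
The product of the two inequalities does not involve $\gamma$.

\begin{theorem}\label{main}
Let $M$ be a closed hyperbolic 3--manifold. There are constants $c,C>0$ such
that the following holds for every regular cover $\wM\to M$ of degree $d$
with $g(\wM)\leq c\sqrt d$.
\begin{enumerate}
\item $\wM$ fibers over the circle, with fiber of genus at most $C\,g(\wM)$.
The fibration is lifted from a cover of $M$ of degree at most $C_0$.
\item Every class in $H^1(\wM;\Z)$ of Thurston norm at most $c\sqrt d$ is a
multiple of the class of this fibration.
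\end{enumerate}
\end{theorem}
\begin{proof}
Write $g=g(\wM)$ and $N=\pi_1\wM$. Since $g\geq2$, we have $d\geq4/c^2$. By
Lemma~\ref{diam},
\begin{equation}\label{big}
\gamma\geq\frac{d}{C_1g}\geq\frac{\sqrt d}{C_1c}.
\end{equation}
So Lemma~\ref{short} applies if $c$ is small. Let $M_1$ and $u$ be as in that
lemma. Write $u=\varphi/\nu$, where $\varphi\in H^1(M_1;\Z)$ is primitive and
$\nu>0$ is rational, and let $\varphi(N)=n\Z$ with $n>0$. Since
$u(N)\subset\Z$, the number $n/\nu$ is a positive integer. Hence
\begin{equation}\label{ratio}
\frac{x(\varphi)}{n}\leq x(u)\leq\frac{C_2}{\gamma}.
\end{equation}

Suppose that $\varphi$ is not fibered. Lemma~\ref{rank}, applied to $M_1$,
together with \eqref{ratio} and \eqref{big}, gives
$$g\geq\rk(N)\geq\frac{n}{16\,x(\varphi)}\geq\frac{\gamma}{16C_2}
\geq\frac{d}{16C_1C_2\,g}.$$
This contradicts $g\leq c\sqrt d$ if $16C_1C_2c^2<1$. So $\varphi$ is
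fibered, and its fibration lifts to $\wM$. The preimage of a fiber of $M_1$
consists of $n$ copies of the fiber $\widetilde F$ of $\wM$. Therefore
$$|\chi(\widetilde F)|\leq\frac{d\,x(\varphi)}{n}\leq\frac{C_2d}{\gamma}
\leq C_1C_2\,g.$$
This proves (1).

For (2), let $\alpha\neq0$ have norm at most $c\sqrt d$. Let $\Sigma$ be a
component of a norm-minimizing surface dual to $\alpha$ with no
null-homologous components. Then $\Sigma$ is incompressible, and
$0<|\chi(\Sigma)|\leq c\sqrt d$. Its inclusion is homotopic to a pleated
surface \cite{Thnotes}, that is, in particular, to a 1--Lipschitz map from a
hyperbolic metric on $\Sigma$. This metric has area $2\pi|\chi(\Sigma)|$, and
its injectivity radius is at least that of $M$. So its diameter is at most
$C|\chi(\Sigma)|$, and $\pi_1\Sigma$ is generated by loops of length at most
$Cc\sqrt d$.

By Lemma~\ref{short}~(3) and \eqref{big}, the value of $u$ on each of these
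loops has absolute value at most $CC_1C_2c^2$. This is less than 1 if $c$ is
small. These values are integers, so they vanish. Then $\Sigma$ lifts to the
infinite cyclic cover $\widetilde F\times\mathbb R$ of $\wM$, and
$[\Sigma]$ is a multiple of $[\widetilde F]$. As this holds for every
component, (2) follows.
\end{proof}

\begin{corollary}\label{circular}
Let $M$ be a closed hyperbolic 3--manifold. There is $c'>0$ such that, if
$\wM\to M$ is a regular cover of degree $d$ and $\alpha\in H^1(\wM;\Z)$ is a
primitive class that is not fibered, then
$$cg(\wM,\alpha)>c'\sqrt d.$$
The exponent $1/2$ cannot be increased.
\end{corollary}
\begin{proof}
We have $x(\alpha)\leq2\,cg(\wM,\alpha)$ and, by Lemma~\ref{genus},
$g(\wM)\leq3\,cg(\wM,\alpha)$. If $cg(\wM,\alpha)\leq c\sqrt d/3$, then
Theorem~\ref{main} shows that $\alpha$ is fibered. For the covers $M_{k,k}$
of Theorem~\ref{tower}, a generator of $H^1$ is not fibered and has circular
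genus at most $2\sqrt d+1$.
\end{proof}

\begin{corollary}
Let $M$ be the manifold of Theorem~\ref{tower}, and let $\sigma$ be a real
number. There is an infinite tower of non-fibered regular covers of $M$ whose
Heegaard genus lies between two positive constant multiples of $d^\sigma$ if
and only if $1/2\leq\sigma\leq1$.
\end{corollary}
\begin{proof}
The condition is necessary by Theorem~\ref{main} and the inequality
$g(\wM)\leq d\,g(M)$. For $\sigma=1$, take the tower $M_{0,j}$. For
$1/2\leq\sigma<1$, take the tower $M_{k,j}$ with
$j=\lceil k\sigma/(1-\sigma)\rceil\geq k$. Its degree $d=3^{k+j}$ satisfies
$d^\sigma\leq3^j\leq3d^\sigma$. In both cases Theorem~\ref{tower}~(4) gives
the required bounds.
\end{proof}

\begin{remark}
The constant $c$ in Theorem~\ref{main} depends on $C_0$, and we have not made
it explicit. The exponent $1/2$ is optimal over all closed hyperbolic
manifolds; we do not claim that every $M$ has non-fibered regular covers
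attaining it.
\end{remark}

\end{document}
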